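\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\GG}{\mathbb G}
\newcommand{\kk}{\Bbbk}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
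\newcommand{\sL}{\mathsf L}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\OO}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pH}{{}^pH}
\newcommand{\on}{\operatorname}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Geometric Satake for the split symmetric pair]{Geometric Satake equivalence for the split symmetric pair in type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the abelian category of equivariant perverse sheaves on the cone of nilpotent symmetric matrices, with coefficients in any field of characteristic different from $2$. It is a category of polynomial representations of a quantum group: the fibre product of two quantum general linear groups at $q=-1$ over the quantum Frobenius map. We deduce a geometric Satake equivalence for $\GL(n,\R)$, in which this quantum group takes the place of the Langlands dual group. In the other direction, the irreducible characters of $q$-Schur algebras at $q=-1$ are computed by the intersection cohomology of nilpotent orbit closures.
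\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the category that underlies Springer theory for the split symmetric pair in type $A$. Chen, Vilonen and Xue \cite{CVX} classified the Fourier transforms of the simple equivariant perverse sheaves on the cone $\cN_N^{\rm sym}$ of nilpotent complex symmetric $N\times N$ matrices. Each of their parameters consists of one irreducible representation of a symmetric group and two irreducible representations of Hecke algebras at $q=-1$. Such Hecke algebras had been found earlier in this setting by Grojnowski \cite{Gr} and Grinberg \cite{G}. The category is not semisimple, even with complex coefficients, so its simple objects do not determine it.

The same difficulty arises for the affine Grassmannian of $\GL(n,\R)$. Nadler \cite{N} extracted a dual group from a semisimple piece of the category of equivariant perverse sheaves on a real affine Grassmannian. The whole category, and its derived version, have been determined for $\GL(n,\mathbb H)$ in \cite{CMNO} and for the Lorentzian and octonionic groups in \cite{CO}. In those cases the perverse sheaves are semisimple. The symmetric variety $\GL(n)/\OO(n)$ attached to $\GL(n,\R)$ has roots of type $N$, and so it lies outside the duality conjectures of \cite{BZSV}.

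We determine both categories. Let $\GL_{-1}(n)$ be the quantum general linear group of Dipper and Donkin \cite{DD} at $q=-1$. In the Drinfeld--Jimbo normalization the parameter is a primitive fourth root of unity. The dual object turns out to be the fibre product
\[
\GG_n=\GL_{-1}(n)\times_{\GL(n)}\GL_{-1}(n)
\]
over the quantum Frobenius map. Let $\kk$ be a field of characteristic different from $2$. Our main result, Theorem~\ref{main}, gives for $n\geq N$ an equivalence
\[
\Perv_{\OO(N)}(\cN_N^{\rm sym},\kk)\simeq\{\text{polynomial representations of $\GG_n$ of degree $N$}\}.
\]
From it we deduce an equivalence of monoidal categories (Theorem~\ref{satake})
\[
\Perv_{\GL(n,\R[[t]])}(\Gr_{\GL(n,\R)},\kk)\simeq\Rep(\GG_n).
\]
Under these equivalences the triples of \cite{CVX} appear through a Steinberg tensor product theorem, and the two Hecke algebras appear through Schur--Weyl duality. We also find that the Euler characteristics of the stalks of IC sheaves determine the irreducible characters of $q$-Schur algebras at $q=-1$, in characteristic zero and in every odd characteristic.

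The proof takes place on the cone of real nilpotent matrices, which is homeomorphic to $\cN_N^{\rm sym}$ by a theorem of Chen and Nadler \cite{CN1}. We use weight functors and the projective objects that represent them, as Mirkovi\'c and Vilonen \cite{MV} do in the complex case. Real weight functors were introduced in \cite{N}. Fusion along the real line makes the weight functor monoidal, so it defines a bialgebra. A computation with $2\times2$ matrices produces the relations of $\GG_n$ in this bialgebra, and a count of connected components shows that there are no further generators or relations. We use neither the decomposition theorem nor the Fourier transform.

For the complex group $\GL(N)$, the description of perverse sheaves on the nilpotent cone by the Schur algebra is due to Mautner \cite{Ma}, and the link with decomposition numbers to Juteau \cite{Ju}. As far as we recall, Chen and Nadler have suggested that split real forms should be related to quantum groups at a fourth root of unity, and we claim no priority for that expectation. We know of no earlier statement or proof of the two equivalences above. The presence of two factors recalls Jacquet's proposal \cite{J} to compare orthogonal periods on $\GL(n)$ with products of two Whittaker coefficients on its double cover, since twisted Whittaker sheaves are governed by quantum groups \cite{Ga}.

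Section~\ref{sec-pre} fixes notation and defines $\GG_n$. Section~\ref{sec-weight} studies the weight functors, and Section~\ref{sec-main} proves the main theorem. Sections~\ref{sec-satake} and~\ref{sec-app} contain the applications. Section~\ref{sec-conj} states a conjecture for other split groups.

\section{Preliminaries}\label{sec-pre}

Throughout, $\kk$ is a field of characteristic different from $2$. Sheaves are sheaves of $\kk$-vector spaces in the classical topology, and functors between them are derived. Equivariant derived categories are those of \cite{BL}, and consist of bounded complexes with finite-dimensional stalks. Comodules are finite-dimensional right comodules.

\subsection{Notation}
For a partition $\lambda$ put $b(\lambda)=\sum_i(i-1)\lambda_i$. We write $\leq$ for the dominance order. We call $\lambda$ \emph{restricted} if $\lambda_i-\lambda_{i+1}\leq1$ for all $i$, that is, if its transpose has distinct parts.

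Let $\N=\Z_{\geq0}$ and let $e_1,\dots,e_n$ denote standard basis vectors. For $\mu\in\N^n$, let $|\mu|$ be the sum of the entries, $\mu^+$ their decreasing rearrangement, and $s(\mu)$ the number of nonzero entries. Put
\[
d(\mu)=\sum_i(n-i)\mu_i.
\]

\subsection{The real and the symmetric nilpotent cone}
Let $G_N=\GL(N,\R)$, let $\cN_N$ be the set of real nilpotent $N\times N$ matrices, and let $D_N=D^b_{G_N}(\cN_N)$. A point of $\cN_N$ makes $\R^N$ into an $\R[t]$-module supported at $0$. Thus $K\in D_N$ can be pulled back to the base of any continuous family $T$ of such modules. We denote the pullback by $K(T)$, or just by $K$.

The orbit $j_\lambda:\cO_\lambda\to\cN_N$ of Jordan type $\lambda$ has dimension $N(N-1)-2b(\lambda)$. The component group of its stabilizer has one factor $\Z/2$ for each distinct part of $\lambda$. This factor is generated by the automorphism equal to $-1$ on one Jordan block of that size and to $1$ on the other blocks.

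We call $K$ \emph{perverse} if, for every $\lambda$, the complex $j_\lambda^*K$ lies in degrees $\leq b(\lambda)$ and $j_\lambda^!K$ lies in degrees $\geq b(\lambda)$. This is the middle perversity, shifted so that local systems on the regular orbit sit in degree $0$. Verdier duality followed by $[-N(N-1)]$ exchanges the two conditions. Let $\cP_N$ be the category of perverse objects. It has finite length, and its simple objects are the sheaves $\IC(\cO_\lambda,\cE)$.

Let $\cP_N^{(n)}$ be the analogous category for the open set of modules generated by $n$ elements. It is the Serre quotient of $\cP_N$ by the simple objects for which $\lambda$ has more than $n$ parts. In particular $\cP^{(n)}_N=\cP_N$ for $n\geq N$.

By the main theorem of \cite{CN1}, there is an $\OO(N,\R)$-equivariant homeomorphism $\cN_N\cong\cN_N^{\rm sym}$ which carries $\cO_\lambda$ onto the $\OO(N,\C)$-orbit of Jordan type $\lambda$. The group $\OO(N,\R)$ is maximal compact in both $G_N$ and $\OO(N,\C)$. Hence both equivariant derived categories are identified with the category of $\OO(N,\R)$-equivariant complexes that are locally constant along the orbits. After a shift we obtain
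\begin{equation}\label{KS}
\cP_N\simeq\Perv_{\OO(N)}(\cN_N^{\rm sym},\kk).
\end{equation}

\subsection{The quantum group}\label{ssec-quantum}
Let $A_{-1}(n)$ be the $\kk$-algebra with generators $x_{ij}$, $1\leq i,j\leq n$, and relations
\begin{equation}\label{DDrel}
\begin{aligned}
x_{il}x_{ik}&=x_{ik}x_{il},\\
x_{jk}x_{il}&=-x_{il}x_{jk}&&(i<j,\ k\leq l),\\
x_{jl}x_{ik}&=x_{ik}x_{jl}-2x_{il}x_{jk}&&(i<j,\ k<l).
\end{aligned}
\end{equation}
This is the bialgebra of \cite{DD} at $q=-1$, with coproduct $x_{ik}\mapsto\sum_jx_{ij}\otimes x_{jk}$. The ordered monomials form a basis of it. The duals of its graded pieces are the $q$-Schur algebras at $q=-1$.

The squares $x_{ij}^2$ are central, and they generate a sub-bialgebra $Z$ isomorphic to the coordinate ring of $n\times n$ matrices. This inclusion is the quantum Frobenius map, and $A_{-1}(n)$ is free over $Z$. Inverting the central grouplike element $\delta=\det(x_{ij}^2)$ gives the Hopf algebra of $\GL_{-1}(n)$. See \cite{DD,D} for these facts.

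Define the graded bialgebra
\[
A(n)=A_{-1}(n)\otimes_ZA_{-1}(n).
\]
It is generated by two families $x_{ij}$ and $y_{ij}$, each satisfying \eqref{DDrel}, subject to
\begin{equation}\label{mixed}
x_{ij}y_{kl}=y_{kl}x_{ij},\qquad x_{ij}^2=y_{ij}^2.
\end{equation}
It is free over $Z$. The ordered monomials in which each $y_{ij}$ has exponent at most $1$ form a basis over $\kk$, so
\begin{equation}\label{dimA}
\sum_N\dim A(n)_N\,z^N=\Big(\frac{1+z}{1-z}\Big)^{n^2}.
\end{equation}
By definition, $\Rep(\GG_n)$ is the category of comodules over $A(n)[\delta^{-1}]$. The $A(n)$-comodules form a full subcategory, whose objects we call \emph{polynomial} representations.

\subsection{Parabolic induction and restriction}
For $K_j\in D_{N_j}$ define
\[
K_1*\dots*K_r=m_!\big(K_1(T^0/T^1)\otimes\dots\otimes K_r(T^{r-1}/T^r)\big).
\]
Here $T=T^0\supset\dots\supset T^r=0$ runs over chains of submodules with $\dim T^{j-1}/T^j=N_j$, and the proper map $m$ forgets the chain. This makes $\bigoplus_ND_N$ a monoidal category. A subquotient of a module generated by $n$ elements is again generated by $n$ elements, so the product is also defined on the corresponding open sets.

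Let $\mu\in\N^n$ with $|\mu|=N$, and write $\R^N=B_1\oplus\dots\oplus B_n$ with $\dim B_i=\mu_i$. Let $\fp=\fl\oplus\fu$ and $\bar\fp=\fl\oplus\bar\fu$ be the block upper and block lower triangular matrices. Let $i,\bar\imath$ be their inclusions into $\mathfrak{gl}(N,\R)$, and $\pi,\bar\pi$ their projections to $\fl$. Put
\[
\Res_\mu K=\pi_!i^*K[\dim\fu],\qquad\Res'_\mu K=\bar\pi_*\bar\imath^{\,!}K[\dim\fu].
\]
These are complexes on $\prod\cN_{\mu_i}$, equivariant for $G_\mu=\prod G_{\mu_i}$. The product $*$ is induction from $\bar\fp$, and the usual adjunctions give
\begin{equation}\label{adj}
\Hom(K_1*\dots*K_n,K)=\Hom(K_1\boxtimes\dots\boxtimes K_n,\ \Res'_\mu K\otimes\omega),
\end{equation}
where $\omega$ is the sign of the determinant of $G_\mu$ on $\fu$.

\section{Weight functors and parabolic induction}\label{sec-weight}

Fix $n$. A submodule $L\subset\R[t]^n$ of finite codimension has a unique \emph{Hermite form}. This is an upper triangular matrix $h$ whose columns are a basis of $L$, with monic diagonal entries and with $\deg h_{ij}<\deg h_{ii}$ for $i<j$. We call $(\deg h_{11},\dots,\deg h_{nn})$ the \emph{type} of $L$. Let $T=\R[t]^n/L$, and let $T_i\subset T$ be the submodule generated by the images $\bar e_1,\dots,\bar e_i$ of the first $i$ basis vectors. Then $\dim T_i/T_{i-1}=\deg h_{ii}$.

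For $\mu\in\N^n$, let $S_\mu\cong\R^{d(\mu)}$ be the set of $L$ with $h_{ii}=t^{\mu_i}$ for all $i$. For $K\in\cP_N$ define
\[
F_\mu(K)=H_c^{d(\mu)}(S_\mu,K(T)),\qquad F(K)=\bigoplus_{|\mu|=N}F_\mu(K).
\]
The group $M=\{\pm1\}^n$ of diagonal sign matrices acts on $\R[t]^n$, and hence on each $F_\mu(K)$. We write its character group $M^\vee$ additively, with basis $\epsilon_1,\dots,\epsilon_n$. Thus $F(K)$ is graded by $X=\Z^n\oplus M^\vee$.

For $m\geq1$ and $\eta=\pm$, let $\cL_\eta$ be the equivariant local system of rank one on $\cO_{(m)}$ on which $-1\in G_m$ acts by the sign $\eta$. Put
\[
\Gamma^m_\eta=\pH^0(j_{(m)!}\cL_\eta),\qquad\Gamma^m=\Gamma^m_+\oplus\Gamma^m_-,
\]
and let $\Gamma^0$ be the unit object.

\begin{proposition}\label{exact}
{\rm(1)} The functor $F_\mu$ is exact, and $H_c^{d(\mu)+i}(S_\mu,K)=F_\mu(\pH^iK)$ for all $K\in D_{|\mu|}$ and all $i$.

{\rm(2)} Let $K=\IC(\cO_\lambda,\cE)$ be simple. Then $F_\mu(K)=0$ unless $\mu^+\leq\lambda$. If $\lambda$ has at most $n$ parts, then $\dim F_\lambda(K)=1$. Hence $F$ induces an exact faithful functor on $\cP^{(n)}_N$.
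\end{proposition}

\begin{proposition}\label{fusion}
{\rm(1)} The product $*$ preserves perverse sheaves.

{\rm(2)} The functor $F$ has a monoidal structure $\phi:F(K_1)\otimes F(K_2)\cong F(K_1*K_2)$ that respects the $X$-gradings.

{\rm(3)} The functor $F_\mu$ is represented by the projective object $\Gamma^\mu=\Gamma^{\mu_1}*\dots*\Gamma^{\mu_n}$.
\end{proposition}

\subsection{Proof of Proposition~\ref{exact}}
We first show that
\begin{equation}\label{braden}
\Res'_\mu\cong\Res_\mu.
\end{equation}
This is the real form of hyperbolic localization \cite{B}, and we include the argument.

Write a matrix as $(z^+,z^0,z^-)\in\fu\oplus\fl\oplus\bar\fu$. A subgroup $\R_{>0}$ of the centre of $G_\mu$ expands $\fu$ and contracts $\bar\fu$. For $\R_{>0}$-equivariant complexes, $\pi_!$ is the $!$-restriction from $\fp$ to $\fl$, and $\bar\pi_*$ is the $*$-restriction from $\bar\fp$ to $\fl$ \cite[Proposition 3.7.5]{KS}. So the two functors agree on complexes supported on $\fp$, and $K\to i_*i^*K$ induces a morphism $\Res'_\mu K\to\Res_\mu K$.

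It remains to show that if $K'$ is $\R_{>0}$-equivariant and $i^*K'=0$, then $\bar\imath^{\,!}K'$ has zero stalk at each $y\in\fl$. Since $K'_y=0$, this says that $\varinjlim H^*(\Omega_\varepsilon,K')=0$, where
\[
\Omega_\varepsilon=\{0<|z^+|<\varepsilon,\ |z^-|<\varepsilon,\ \|z^0-y\|<\varepsilon\}.
\]
Here we choose $|z^\pm|$ to be proper continuous functions that vanish only at $0$ and are homogeneous of degree $\pm1$ for $\R_{>0}$. Moving along orbits maps $\Omega_\varepsilon$ onto
\[
\{|z^+|=1,\ |z^-|<\varepsilon^2,\ \|z^0-y\|<\varepsilon\},
\]
and the fibres are open intervals. So the two sets have the same cohomology. The latter sets shrink to a compact subset of $\fp$, on which $K'$ vanishes. This proves \eqref{braden}.

Next we show that $\Res_\mu$ is $t$-exact. Let $y\in\fl$ be nilpotent, and let $b(y)$ be the sum of the values of $b$ on the Jordan types of its $n$ blocks. By \cite[Proposition 1.2(a)]{L}, the dimension of $(y+\fu)\cap\cO_\lambda$ is at most
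\[
\tfrac12(\dim\cO_\lambda-\dim G_\mu y)=\dim\fu-b(\lambda)+b(y).
\]
Indeed, this holds for the complex varieties, and the real dimension of the set of real points is at most the complex dimension. So for perverse $K$ we have $H^i_c(y+\fu,K)=0$ when $i>\dim\fu+b(y)$. Thus $\Res_\mu$ is right $t$-exact. Applying this to $\bar\fp$ and dualizing shows that $\Res'_\mu$ is left $t$-exact. Now \eqref{braden} gives $t$-exactness.

Let $x_\mu\in\fl$ be regular nilpotent in each block. Let $c_i\in B_i$ be a cyclic vector, with $c_i=0$ if $\mu_i=0$. Consider the tuples $(x,\bar e_1,\dots,\bar e_n)$ with
\[
x\in x_\mu+\fu,\qquad\bar e_i\in c_i+B_1+\dots+B_{i-1}.
\]
They form a trivial $(1+\fu)$-torsor over $S_\mu$, and a trivial bundle with fibre $\R^{d(\mu)}$ over $x_\mu+\fu$. Therefore
\begin{equation}\label{stalk}
H_c^{d(\mu)+i}(S_\mu,K)\cong H^i(\Res_\mu K)_{x_\mu}.
\end{equation}
The stalk at $x_\mu$ is a $t$-exact functor, so (1) follows.

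The point $x_\mu$ lies in the closure of the orbit of every point of $x_\mu+\fu$. Hence all modules in the family over $S_\mu$ have Jordan type $\geq\mu^+$, which gives the vanishing in (2). The part of $S_\lambda$ of Jordan type exactly $\lambda$ is the orbit of $\on{diag}(t^{\lambda_i})$ under the upper unitriangular matrices over $\R[[t]]$ (see \cite[\S3]{MV}). In Hermite form it is the cell
\begin{equation}\label{topcell}
\{h\in S_\lambda\mid t^{\lambda_j}\text{ divides }h_{ij}\text{ for all }i<j\}.
\end{equation}
So $H^*_c(S_\lambda,K)$ is the compactly supported cohomology of $\cE$ on a cell. It has dimension one. \qed

\subsection{Proof of Proposition~\ref{fusion}}\label{ssec-fusion}
Let $K_j\in\cP_{N_j}$ for $1\leq j\leq r$. Let $Y_\mu$ be the space of pairs consisting of a point $(a_1,\dots,a_r)\in\R^r$ and a chain
\[
\R[t]^n=L_0\supset L_1\supset\dots\supset L_r,
\]
where $L_r$ has type $\mu$, and $L_{j-1}/L_j$ has dimension $N_j$ and is supported at $a_j$. Using the nilpotent operator $t-a_j$ on the $j$-th quotient, we form the complex $\cK=\bigotimes_jK_j(L_{j-1}/L_j)$ on $Y_\mu$. Let $f:Y_\mu\to\R^r$ be the projection.

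We can write uniquely $L_j=h_1\cdots h_jL_0$, where $h_j$ is in Hermite form with diagonal entries $(t-a_j)^{\nu^j_i}$. The type of $L_j$ is $\nu^1+\dots+\nu^j$. Fixing all these types gives a decomposition into locally closed strata
\begin{equation}\label{strata}
Y_\mu=\bigsqcup_{\nu^1+\dots+\nu^r=\mu}\R^r\times S_{\nu^1}\times\dots\times S_{\nu^r}.
\end{equation}
The partial sums of a type are ranks of linear maps. By their semicontinuity, the strata can be ordered so that initial unions are closed. On each stratum $\cK$ is the pullback of $K_1\boxtimes\dots\boxtimes K_r$.

By Proposition~\ref{exact} and the additivity of $d$, the complex $f_!\cK$ is an iterated extension of constant sheaves, all placed in degree $d(\mu)$. It is therefore a local system on $\R^r$ placed in that degree. Its fibre at the origin is $H^*_c(S_\mu,K_1*\dots*K_r)$. So $F$ kills $\pH^i(K_1*\dots*K_r)$ for $i\neq0$. Taking $n$ large gives (1).

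Suppose that $a_1,\dots,a_k$ are all smaller than $a_{k+1},\dots,a_r$. Then $L_0/L_r$ is canonically the direct sum of its parts supported at the two sets of points, and their types add up to $\mu$. Over this open subset of $\R^r$ we thus have a factorization $Y_\mu=\bigsqcup_{\mu'+\mu''=\mu}Y_{\mu'}\times Y_{\mu''}$, compatible with $\cK$.

For $r=2$, the K\"unneth formula now identifies the fibre of $\bigoplus_\mu R^{d(\mu)}f_!\cK$ at a point with $a_1<a_2$ with $F(K_1)\otimes F(K_2)$. We define $\phi$ to be parallel transport from there to the origin. It respects the gradings, because $M$ acts on $Y_\mu$ over $\R^r$.

For associativity take $r=3$. By proper base change, the local system restricts on the planes $a_1=a_2$ and $a_2=a_3$ to those of $(K_1*K_2,K_3)$ and $(K_1,K_2*K_3)$. Use the factorizations over $\{a_1,a_2<a_3\}$ and $\{a_1<a_2,a_3\}$. They show that both $\phi(\phi\otimes1)$ and $\phi(1\otimes\phi)$ are parallel transport from $\{a_1<a_2<a_3\}$ to the origin. These agree because $\R^3$ is simply connected. This proves (2).

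Put $J_m=j_{(m)!}(\cL_+\oplus\cL_-)$ and $J_0=\Gamma^0$. By (1), the complex $J_{\mu_1}*\dots*J_{\mu_n}$ lies in perverse degrees $\leq0$, and its $\pH^0$ is $\Gamma^\mu$. By \eqref{adj} and \eqref{braden}, for perverse $K$ we have
\[
\Hom(\Gamma^\mu,K)=\Hom(J_{\mu_1}\boxtimes\dots\boxtimes J_{\mu_n},\ \Res_\mu K\otimes\omega).
\]
The external product is the extension by zero of the local system on $G_\mu x_\mu$ attached to the regular representation of the component group. So the right side is the stalk of $\Res_\mu K$ at $x_\mu$, which is $F_\mu(K)$ by \eqref{stalk}. This proves (3). \qed

\section{Perverse sheaves on the nilpotent cone}\label{sec-main}

Let $V_\pm=\Gamma^1_\pm$ be the two simple objects of $\cP_1$. Thus $V_+$ is constant, and $V_-(T)$ is the orientation sheaf $\on{or}(T)$ of the line $T$. The spaces $F(V_+)$ and $F(V_-)$ have bases $v_1,\dots,v_n$ and $w_1,\dots,w_n$, given by orientation classes of the cells $S_{e_i}$. For $w_i$ we trivialize $\on{or}(T)$ by $\bar e_i$. The degrees of these vectors in $X$ are
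\begin{equation}\label{degrees}
\deg v_i=(e_i,\kappa_i),\qquad\deg w_i=(e_i,\kappa_i+\epsilon_i),\qquad\text{where }\kappa_i=\sum_{j>i}(\epsilon_i+\epsilon_j).
\end{equation}

\begin{theorem}\label{main}
For every $n\geq1$, the functor $F$ lifts to an equivalence of monoidal categories
\[
\bigoplus_{N\geq0}\cP_N^{(n)}\xrightarrow{\ \sim\ }A(n)\text{\rm-comod}.
\]
It takes $V_+$ and $V_-$ to the comodules $v_j\mapsto\sum_iv_i\otimes x_{ij}$ and $w_j\mapsto\sum_iw_i\otimes y_{ij}$. In particular, for $n\geq N$,
\[
\Perv_{\OO(N)}(\cN_N^{\rm sym},\kk)\simeq A(n)_N\text{\rm-comod}.
\]
\end{theorem}

\subsection{Proof of Theorem~\ref{main}}
On $\cP_N$ the functor $F$ is represented by the projective object $\bigoplus_{|\mu|=N}\Gamma^\mu$. Let $C_N$ be the coalgebra dual to $\End(F|_{\cP_N})$. By Proposition~\ref{exact}(2) and Morita theory, $F$ identifies $\cP_N^{(n)}$ with $C_N$-comod. By the Yoneda lemma, $\bigoplus_\mu F(\Gamma^\mu)$ is the regular representation of $\End(F|_{\cP_N})$. Hence $C_N$ is spanned by the matrix coefficients of the $F(\Gamma^\mu)$, and
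\begin{equation}\label{dimC}
\dim C_N=\sum_{|\mu|=N}\ \prod_{i=1}^n\dim F(\Gamma^{\mu_i}).
\end{equation}

Any monoidal structure on $F$ makes $C=\bigoplus C_N$ a graded bialgebra and makes the equivalence monoidal \cite[\S5.4]{EGNO}. The product of matrix coefficients of $K_1$ and $K_2$ is then the corresponding matrix coefficient of $K_1*K_2$. So we have to identify $C$ with $A(n)$. We begin with a count.

\begin{lemma}\label{count}
Let $m\geq1$ and $\eta=\pm$. Then $\dim F_\mu(\Gamma^m_\eta)=2^{s(\mu)-1}$ whenever $|\mu|=m$. Moreover, the $C$-comodule $F(\Gamma^m_\eta)$ embeds in a direct sum of comodules $F(V_{\eta_1}*\dots*V_{\eta_m})$.
\end{lemma}

\begin{proof}
Let $S^\circ\subset S_\mu$ be the open set where $T$ is cyclic. By Proposition~\ref{exact}(1),
\[
F_\mu(\Gamma^m_\eta)=H_c^{d(\mu)}(S^\circ,\cL_\eta).
\]
The module $T$ is cyclic exactly when $h(0)$ has corank one. If $\mu_i=0$, then the $i$-th row of $h$ is $e_i$, and we may delete row and column $i$. What remains of $h(0)$ is strictly upper triangular of size $s(\mu)$. It has corank one exactly when its $s(\mu)-1$ superdiagonal entries are nonzero. Thus $S^\circ$ is a manifold of dimension $d(\mu)$ with $2^{s(\mu)-1}$ components, and $\dim F_\mu(\Gamma^m_\eta)\leq2^{s(\mu)-1}$.

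Let $K=V_{\eta_1}*\dots*V_{\eta_m}$ with $\eta_1\cdots\eta_m=\eta$. A cyclic module supported at $0$ has a unique composition series. So $K$ restricts to $\cL_\eta$ on the regular orbit, and we get a morphism $\Gamma^m_\eta\to K$.

We have $F_\mu(K)=H_c^{d(\mu)}(f^{-1}(0),\cK)$ in the notation of \S\ref{ssec-fusion}. Let $Y^{\rm cl}\subset f^{-1}(0)$ be the closed set where the composition series $T^j=L_j/L_m$ refines the filtration $T_i$. This is the stratum with $\nu^j=e_{i_j}$ and $i_1\geq\dots\geq i_m$, so it is a cell of dimension $d(\mu)$. The preimage of $S^\circ$ in $f^{-1}(0)$ is a copy of $S^\circ$, and it is a nonempty open subset of $Y^{\rm cl}$. Therefore the $M$-equivariant composite
\[
F_\mu(\Gamma^m_\eta)\to F_\mu(K)\to H^{d(\mu)}_c(Y^{\rm cl},\cK)\cong\kk
\]
is surjective.

On $Y^{\rm cl}$ the line $T^{j-1}/T^j$ is spanned by a fixed power of $t$ times $\bar e_{i_j}$. So $M$ acts on the target by the orientation character of $Y^{\rm cl}$ plus $\sum_{\eta_j=-}\epsilon_{i_j}$. As the signs $\eta_j$ vary with product $\eta$, this takes $2^{s(\mu)-1}$ different values. Functionals with different characters are linearly independent. Hence the map $F_\mu(\Gamma^m_\eta)\to\bigoplus_KF_\mu(K)$ has rank at least $2^{s(\mu)-1}$. Both assertions follow.
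\end{proof}

The lemma shows that $C$ is generated as an algebra by the matrix coefficients of $V_+$ and $V_-$. It also gives $\sum_m\dim F(\Gamma^m)z^m=\big(\frac{1+z}{1-z}\big)^n$. By \eqref{dimC} and \eqref{dimA} we conclude that $\dim C_N=\dim A(n)_N$. The homomorphism in the next proposition is therefore an isomorphism. Together with \eqref{KS}, this proves Theorem~\ref{main}.

\begin{proposition}\label{relations}
After multiplying $\phi$ by a suitable bicharacter $X\times X\to\{\pm1\}$, there is a bialgebra homomorphism $A(n)\to C$ that sends $x_{ij}$ and $y_{ij}$ to the matrix coefficients of $V_+$ and $V_-$ in the bases $(v_i)$ and $(w_i)$.
\end{proposition}

\begin{proof}
We write $gg'$ for $\phi(g\otimes g')$, and let each of $g,g'$ stand for $v$ or $w$. By \eqref{degrees}, the degrees of the $2n$ vectors $v_i,w_i$ form a basis of $X/2X$. Multiplying $\phi$ by a bicharacter preserves associativity, and it allows us to change the signs of all the products $g_ig'_j$ independently. It will therefore suffice to compute these products up to sign. The local systems below are orientation sheaves, so their stalks have generators that are canonical up to sign.

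\smallskip
\emph{Step 1: products in degree two.} We use the family $Y_\mu$ of \S\ref{ssec-fusion} with $r=2$ and $N_1=N_2=1$. For $\mu=2e_i$ it has a single stratum. So $g_ig'_i$ is an orientation class of the cell $S_{2e_i}$.

Let $\mu=e_i+e_j$ with $i<j$. Then $T=L_0/L_2$ has basis $\bar e_i,\bar e_j$, in which $t$ acts by a matrix
\[
\begin{pmatrix}p&u\\0&p'\end{pmatrix},\qquad\{p,p'\}=\{a_1,a_2\}.
\]
The submodule $L_1$ corresponds to an eigenline $\ell\subset T$ with eigenvalue $a_2$. The other vectors $\bar e_k$ contribute a Euclidean factor on which our sheaves and morphisms do not depend. We drop this factor, which affects only signs. What remains is independent of $i$, $j$ and $n$.

Restrict to $(a_1,a_2)=(0,a)$ with $0\leq a\leq1$. The fibre $Y_0$ over $a=0$ consists of the circle $\{u=0,\ \ell\in\R\mathbb P^1\}$ and the two rays $\{\pm u>0,\ \ell=[1:0]\}$. The fibre over $a>0$ consists of two disjoint lines, each with coordinate $u$:
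\[
\{(p,p')=(a,0),\ \ell=[1:0]\}\qquad\text{and}\qquad\{(p,p')=(0,a),\ \ell=[u:a]\}.
\]
Under factorization they correspond to $g_j\otimes g'_i$ and $g_i\otimes g'_j$ respectively.

Over $0<a<1$ each line sweeps out a $2$-cell, and parallel transport in Borel--Moore homology is computed by the boundary of this cell. As $a\to0$ the first line tends to the union of the rays. The second runs along the negative ray, once around the circle, and then along the positive ray. So the basis dual to $g_jg'_i,\ g_ig'_j$ consists of two Borel--Moore cycles $\gamma',\gamma''$ on $Y_0$, with coefficients in $\cK$, whose multiplicities are
\begin{equation}\label{cycles}
\begin{array}{c|ccc}
&u<0&\text{circle}&u>0\\\hline
\gamma'&\pm1&0&\pm1\\
\gamma''&\pm1&\pm1&\pm1
\end{array}
\end{equation}

\smallskip
\emph{Step 2: the relations \eqref{DDrel}.} We have $V_\eta*V_\eta=m_!\cK$, where $m:T^*\R\mathbb P^1\to\cN_2$ contracts the zero section $S^1$ of a cylinder. The local system $\cK$ is $\kk$ or $\on{or}(T)$. In either case it is a constant sheaf twisted by a character of $G_2$.

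Let $W_\eta\in\cP_2$ be the skyscraper sheaf at $0$ with stalk $H^1(S^1,\cK)$, placed in degree $b(1,1)=1$. Restriction to $S^1$ gives a morphism $\rho:V_\eta*V_\eta\to W_\eta$. The normal bundle of $S^1$ is its cotangent bundle, so $G_2$ acts by the same character on the lines $H^1_{S^1}(T^*\R\mathbb P^1,\cK)$ and $H^1(S^1,\cK)$. This gives a nonzero morphism $\iota:W_\eta\to V_\eta*V_\eta$, which is injective because $W_\eta$ is simple. We have $\rho\iota=0$, because the normal bundle is trivial.

Take $\eta=+$. By \eqref{stalk}, $F(W_+)$ has one basis vector $z_{ij}$ in each weight $e_i+e_j$ with $i<j$. On this weight space $F(\rho)$ is evaluation on the circle. The coefficients are constant, so \eqref{cycles} shows that the class of the circle is $\pm\gamma'\pm\gamma''$. After changing signs we may assume that
\[
F(\rho)(v_iv_j)=F(\rho)(v_jv_i)=z_{ij}.
\]
Put $E=F(\iota\rho)$. Since $F(\iota)$ is injective and $\rho\iota=0$, we get
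\[
E(v_iv_i)=0,\qquad E(v_iv_j)=E(v_jv_i)=c_{ij}(v_iv_j-v_jv_i)\quad(i<j),
\]
with $c_{ij}\neq0$. The scalar $c_{ij}$ is a diagonal entry of $E$. It depends only on the operator and on the ordered pair of lines $\kk v_iv_j$, $\kk v_jv_i$, and not on the choices of sign. By Step 1 it is independent of $i$ and $j$. We rescale $\iota$ so that $c_{ij}=1$.

Denote the matrix coefficients of $V_+$ and $V_-$ in $C$ again by $x_{ij}$ and $y_{ij}$. Since $E$ is a comodule map, it commutes with the matrix whose entry in position $(ij,kl)$ is $x_{ik}x_{jl}$. For $i<j$ and $k<l$, the positions $(ii,kl)$, $(ij,kk)$, $(ij,kl)$ and $(ij,lk)$ give
\begin{gather*}
0=x_{ik}x_{il}-x_{il}x_{ik},\qquad x_{ik}x_{jk}+x_{jk}x_{ik}=0,\\
x_{ik}x_{jl}+x_{jk}x_{il}=x_{ik}x_{jl}-x_{il}x_{jk}=x_{il}x_{jk}+x_{jl}x_{ik},
\end{gather*}
where the second equation holds for every $k$. These are the relations \eqref{DDrel}. The same argument with $\eta=-$ gives them for the $y_{ij}$.

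\smallskip
\emph{Step 3: the Frobenius relation.} Let $I_\eta=\ker\rho/\on{im}\iota\in\cP_2$. Step 2 with $n=2$ shows that $F_{(1,1)}(I_\eta)=0$, so $I_\eta$ has no composition factor supported at $0$. On the regular orbit $T$ has a canonical orientation, given by $(v,tv)$ for any generator $v$. So both $I_+$ and $I_-$ restrict there to the trivial equivariant local system, and
\[
I_+\cong\IC(\cO_{(2)},\kk)\cong I_-.
\]
The spaces $F(I_+)$ and $F(I_-)$ have bases $(v_iv_i)$ and $(w_iw_i)$, with matrix coefficients $x_{ij}^2$ and $y_{ij}^2$. All modules over $S_{2e_i}$ are cyclic. By Step 1 the isomorphism therefore sends $v_iv_i$ to $\pm w_iw_i$. Changing the signs of the $w_iw_i$ does not affect Step 2, and we obtain $x_{ij}^2=y_{ij}^2$.

\smallskip
\emph{Step 4: the commutation relation.} For $V_+*V_-$ and $V_-*V_+$ the local system $\cK$ has monodromy $-1$ around $S^1$. Since $\on{char}\kk\neq2$, the stalks at $0$ vanish. So these two sheaves are the extensions by zero of $\on{or}(tT)$ and $\on{or}(T/tT)$ from the regular orbit. Multiplication by $t$ identifies them.

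In weight $2e_i$ this isomorphism sends $v_iw_i$ to $\pm w_iv_i$. In weight $e_i+e_j$ both weight spaces are $H^1_c$ of the two rays, and the isomorphism acts by a sign on each ray. The cycles $\gamma',\gamma''$ are linearly independent. So by \eqref{cycles} their restrictions to the rays are $(1,1)$ and $(1,-1)$, up to sign and order. Hence the isomorphism matches the two product bases up to sign and order. The $X$-grading fixes the order, and we get $v_iw_j\mapsto\pm w_jv_i$ for all $i,j$.

After changing the signs of the $w_jv_i$, the flip is a comodule map. This says that the $x$'s commute with the $y$'s. All the relations \eqref{DDrel} and \eqref{mixed} now hold in $C$. The resulting algebra map respects coproducts and counits, because it does so on generators.
\end{proof}

\begin{remark}
The group used in \cite{CVX} is $\SO(N)$. An $\SO(N)$-equivariant perverse sheaf is the same as an $\OO(N)$-equivariant one, $K$, together with an involutive isomorphism $K\cong K\otimes\det$. For odd $N$ we have $\OO(N)=\SO(N)\times\{\pm1\}$, and the category for $\SO(N)$ is that of comodules over the part of $A(n)_N$ of even degree in the $y_{ij}$.
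\end{remark}

\section{The affine Grassmannian of \texorpdfstring{$\GL(n,\R)$}{GL(n,R)}}\label{sec-satake}

Let $\Gr$ be the space of $\R[[t]]$-lattices in $\R((t))^n$. In this section $L_0=\R[[t]]^n$ and $\cG=\GL(n,\R[[t]])$. The $\cG$-orbits on $\Gr$ are indexed by weakly decreasing $\lambda\in\Z^n$, and they have dimension $(n-1)|\lambda|-2b(\lambda)$. We define perverse sheaves by means of the function $b(\lambda)$, as before. On each connected component this is the middle perversity up to a shift. Let $\Sat_n$ be the category of $\cG$-equivariant perverse sheaves supported on finitely many orbits.

\begin{theorem}\label{satake}
The category $\Sat_n$ is closed under convolution, and there is an equivalence of monoidal categories $\Rep(\GG_n)\simeq\Sat_n$.
\end{theorem}

\begin{proof}
For $K\in\cP^{(n)}_N$, let $\Phi(K)$ be the complex $K(L_0/L)$ on the closed set of lattices $L\subset L_0$ of colength $N$. This set is the quotient by a free action of $G_N$ of
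\[
Q=\{(x,\bar e_1,\dots,\bar e_n)\in\cN_N\times(\R^N)^n\mid\text{the $\bar e_i$ generate $\R^N$ under $x$}\}.
\]
Since $Q$ is open in a vector bundle over $\cN_N$, the complex $\Phi(K)$ is perverse. Lattices between $L$ and $L_0$ correspond to submodules of $L_0/L$. So by proper base change $\Phi$ is monoidal for $*$ and convolution.

We claim that
\begin{equation}\label{deep}
\parbox{0.85\textwidth}{$\Phi$ is an equivalence from the sheaves supported on $\{\dim T/tT=n\}$ to the objects of $\Sat_n$ supported on $\{L\subset tL_0\}$.}
\end{equation}
Let $\cN'\subset\cN_N$ be the set of matrices of corank $n$, and let $Q'$ be its preimage in $Q$. On $Q'$ the $\bar e_i$ project to a basis of $\on{coker}x$. Hence $\OO(n,\R)\subset\cG$ acts freely on $Q'$, and $Q'/\OO(n,\R)\to\cN'$ is a fibre bundle with contractible fibres. So pullback to $(G_N\times\OO(n,\R))$-equivariant complexes on $Q'$ is fully faithful. Restriction of equivariance from $\cG$ to its maximal compact subgroup $\OO(n,\R)$ is also fully faithful. It follows that $\Phi$ is fully faithful on $D^b_{G_N}(\cN')$.

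For $L\subset tL_0$, the stabilizer of $L$ in $\cG$ maps onto $\on{Aut}(L_0/L)$ with connected kernel $1+\Hom(L_0,L)$. So every equivariant local system on the orbit of $L$ is a pullback. The extensions by zero of these local systems generate the derived category. Thus $\Phi$ is a $t$-exact equivalence between the derived categories in question, and \eqref{deep} follows.

By Theorem~\ref{main} we may regard $\Phi$ as a monoidal functor on polynomial representations. The comodule $\delta$ has dimension one and weight $(2,\dots,2)$. By Proposition~\ref{exact}(2), $\cD=\Phi(\delta)$ is a sheaf of rank one supported at the point $t^2L_0$. Convolution with $\cD$ on either side is translation by $t^2$, up to a shift and a twist by a character. It is invertible and $t$-exact.

For $R\in\Rep(\GG_n)$, choose $r,r'\geq0$ such that $\delta^r\otimes R\otimes\delta^{r'}$ is polynomial, and put
\[
\Phi(R)=\cD^{-r}*\Phi(\delta^r\otimes R\otimes\delta^{r'})*\cD^{-r'}.
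\]
The monoidal structure identifies these objects compatibly for different $(r,r')$. Using $(r,0)$ for $R$ and $(0,r')$ for $R'$ gives an isomorphism $\Phi(R)*\Phi(R')\cong\Phi(R\otimes R')$. Its associativity can be checked after convolving on the left with a high power of $\cD$, where it reduces to associativity for polynomial representations.

For large $r$, the sheaf corresponding to $\delta^r\otimes R$ is supported on $\{\dim T/tT=n\}$. Likewise, every object of $\Sat_n$ is supported on $\{L\subset tL_0\}$ after convolution with a high power of $\cD$. So \eqref{deep} shows that the extended functor is fully faithful with essential image $\Sat_n$.
\end{proof}

\begin{remark}
Chen and Nadler \cite{CN2} construct, for $\kk=\C$, a $t$-exact equivalence between the Satake category of a real group and that of the associated symmetric variety. Through it, Theorem~\ref{satake} also describes the $\GL(n,\C[[t]])$-equivariant perverse sheaves on the loop space of $\GL(n)/\OO(n)$.
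\end{remark}

\section{Representations of Hecke algebras and \texorpdfstring{$q$}{q}-Schur algebras}\label{sec-app}

In this section partitions have at most $n$ parts. Let $\sL_{-1}(\alpha)$ be the simple $A_{-1}(n)$-comodule of highest weight $\alpha$. Let $\sL(\nu)^{\Fr}$ be the simple representation of $\GL(n)$ of highest weight $\nu$, viewed as a $Z$-comodule. Let $\mathfrak m\subset Z$ be the ideal of the identity matrix. We use the following fact \cite[\S3.2]{D}: for restricted $\alpha$, the $\sL_{-1}(\alpha)$ remain absolutely simple and pairwise non-isomorphic over $A_{-1}(n)/\mathfrak mA_{-1}(n)$.

\begin{corollary}\label{simples}
The simple objects of $\bigoplus_N\cP^{(n)}_N$ correspond bijectively to the comodules
\[
\sL(\alpha,\beta,\nu)=\big(\sL_{-1}(\alpha)\boxtimes\sL_{-1}(\beta)\big)\otimes\sL(\nu)^{\Fr},
\]
where $\alpha,\beta$ are restricted and $\nu$ is arbitrary. The comodule $\sL(\alpha,\beta,\nu)$ corresponds to $\IC(\cO_\lambda,\cE)$ with $\lambda=\alpha+\beta+2\nu$. The sign change on the $i$-th Jordan block acts on $\cE$ by
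\[
(-1)^{\beta_i+\sum_{j\neq i}\min(\lambda_i,\lambda_j)}.
\]
\end{corollary}

\begin{proof}
The matrix coefficients of all the $\sL_{-1}(\alpha)\boxtimes\sL_{-1}(\beta)$ are linearly independent modulo $\mathfrak m$. As $A(n)$ is free over the domain $Z$, they are linearly independent over $Z$. Hence the matrix coefficients of all the $\sL(\alpha,\beta,\nu)$ are linearly independent over $\kk$. So these comodules are simple and pairwise non-isomorphic.

By Proposition~\ref{exact}(2), the orbit is given by the highest weight $\lambda=\alpha+\beta+2\nu$. A positive integer can be written in exactly two ways as $a+a'+2c$ with $a,a'\in\{0,1\}$ and $c\geq0$. Applying this to the nonzero differences $\lambda_i-\lambda_{i+1}$, we see that the triples with given $\lambda$ are as many as the irreducible equivariant local systems on $\cO_\lambda$. So the list is complete.

By \eqref{degrees}, $M$ acts on the weight space $F_\lambda$ by $\sum\lambda_i\kappa_i+\sum\beta_i\epsilon_i$. It acts on the orientation of the cell \eqref{topcell} by $\sum_{i<j}(\lambda_i-\lambda_j)(\epsilon_i+\epsilon_j)$. The difference, $\sum_{i<j}\lambda_j(\epsilon_i+\epsilon_j)+\sum\beta_i\epsilon_i$, is its character on the stalk of $\cE$.
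\end{proof}

After transposition these are the triples of \cite[\S4]{CVX}, with the pair $(\alpha,\beta)$ ordered because we work with $\OO(N)$. The Hecke algebras of that paper also appear. Let $\cH_{a,-1}$ be the Hecke algebra of the symmetric group on $a$ letters over $\kk$, with parameter $-1$.

\begin{corollary}
The real Springer sheaf $(V_+\oplus V_-)^{*N}$ is projective in $\cP_N$, and its endomorphism algebra is
\[
\bigoplus_{a=0}^N\on{Mat}_{\binom Na}\big(\cH_{a,-1}\otimes\cH_{N-a,-1}\big).
\]
Its simple quotients are the $\sL(\alpha,\beta,\emptyset)$ with $|\alpha|+|\beta|=N$.
\end{corollary}

\begin{proof}
Take $n=N$. The sheaf is $\Gamma^{(1^N)}$. So it is projective, and its endomorphism algebra has dimension $\dim F_{(1^N)}(\Gamma^{(1^N)})=2^NN!$. By quantum Schur--Weyl duality \cite{DD,D}, the displayed algebra is the endomorphism algebra of the same comodule over $A_{-1}(n)\otimes A_{-1}(n)$. It is therefore a subalgebra, and it has the same dimension.

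A simple object is a quotient exactly when it has the weight $(1^N)$. This is impossible if $\nu\neq\emptyset$. It holds if $\nu=\emptyset$, because $\sL_{-1}(\alpha)$ has the weight $(1^{|\alpha|})$, and all its permutations, when $\alpha$ is restricted \cite[\S4.3]{D}.
\end{proof}

For $K\in\cP_N$ put $\on{ch}K=\sum_\mu\dim F_\mu(K)z^\mu$. Let $\chi_\lambda(K)$ be the Euler characteristic of the stalk of $K$ on $\cO_\lambda$. Let $P_\lambda(z;t)$ be the Hall--Littlewood polynomial in $z=(z_1,\dots,z_n)$.

\begin{corollary}\label{HL}
If $K$ is the simple perverse sheaf attached to $(\alpha,\beta,\nu)$, then
\[
\sum_\lambda(-1)^{b(\lambda)}\chi_\lambda(K)P_\lambda(z;-1)=\on{ch}\sL_{-1}(\alpha)(z)\cdot\on{ch}\sL_{-1}(\beta)(z)\cdot\on{ch}\sL(\nu)(z_1^2,\dots,z_n^2).
\]
\end{corollary}

\begin{proof}
The right side is $\on{ch}K$, by Corollary~\ref{simples}. For an invariant function $\varphi$ on $\cN_N$ put
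\[
\on{ch}\varphi=\sum_\mu(-1)^{d(\mu)}z^\mu\int_{S_\mu}\varphi\,d\chi_c,
\]
where we integrate against the compactly supported Euler characteristic. By Proposition~\ref{exact}(1), $\on{ch}K=\sum_\lambda\chi_\lambda(K)\on{ch}1_{\cO_\lambda}$. By \eqref{strata}, $\on{ch}$ is multiplicative for the product of functions induced by $*$. It sends $1_{\cO_{(1^r)}}$ to $(-1)^{b(1^r)}$ times the $r$-th elementary symmetric polynomial.

The $r$-dimensional subspaces of $\ker t\subset T$ with quotient of a given Jordan type form a union of Schubert cells, with the same combinatorics over every field \cite[II.4]{Mac}. Since $\chi_c(\R^k)=(-1)^k$, the structure constants for right multiplication by $1_{\cO_{(1^r)}}$ are the Hall polynomials evaluated at $-1$. By unitriangularity, products of these functions span all invariant functions. So \cite[III (3.4)]{Mac} gives $\on{ch}1_{\cO_\lambda}=(-1)^{b(\lambda)}P_\lambda(z;-1)$.
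\end{proof}

The comodules with $\beta=\emptyset$ are all the simple modules of the $q$-Schur algebras at $q=-1$. So Corollary~\ref{HL} expresses their characters through IC stalks on $\cN_N^{\rm sym}$. When $\kk$ has odd characteristic $\ell$, the same stalks then determine, by \cite{DJ}, the $\ell$-modular decomposition numbers of the unipotent characters of $\GL(N,\mathbb F_q)$ for every $q\equiv-1\pmod\ell$.

\section{Conjecture for other split groups}\label{sec-conj}

The results above are confined to type $A$. We end with a possible extension, which we do not prove.

Let $G$ be a split simply laced real reductive group with simply connected derived group. Assume that its cocharacter lattice $\Lambda$ has a unimodular form, invariant under the Weyl group, which identifies coroots with roots. Examples are $\GL(n)$, the group $E_8$, and their Levi subgroups. Let $\Rep_v(G^\vee)$ be the category of finite-dimensional representations of Lusztig's quantum group at $v=\sqrt{-1}$. Let $\mathcal F$ be its Frobenius subcategory, which consists of the modules with weights in $2\Lambda$.

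\begin{conjecture}
The category of $G(\R[[t]])$-equivariant perverse sheaves with complex coefficients on the real affine Grassmannian of $G$ is monoidally equivalent to
\[
\Rep_v(G^\vee)\boxtimes_{\mathcal F}\Rep_{v^{-1}}(G^\vee).
\]
\end{conjecture}

The weight functors and their fusion make sense for every split group. The part of our proof that is special to type $A$ is the use of the polynomial subcategory and of its projective generators $\Gamma^\mu$.

\begin{thebibliography}{CMNO}

\bibitem[BZSV]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BL]{BL} J. Bernstein and V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.

\bibitem[B]{B} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[CMNO]{CMNO} T.-H. Chen, M. Macerato, D. Nadler and J. O'Brien, \emph{Quaternionic Satake equivalence}, arXiv:2207.04078.

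\bibitem[CN1]{CN1} T.-H. Chen and D. Nadler, \emph{Real and symmetric matrices}, Duke Math. J. 172 (2023).

\bibitem[CN2]{CN2} T.-H. Chen and D. Nadler, \emph{Real groups, symmetric varieties and Langlands duality}, arXiv:2403.13995.

\bibitem[CO]{CO} T.-H. Chen and J. O'Brien, \emph{Lorentzian and octonionic Satake equivalence}, preprint, 2024.

\bibitem[CVX]{CVX} T.-H. Chen, K. Vilonen and T. Xue, \emph{Springer correspondence for the split symmetric pair in type $A$}, Compos. Math. 154 (2018); arXiv:1608.06034.

\bibitem[DD]{DD} R. Dipper and S. Donkin, \emph{Quantum $GL_n$}, Proc. London Math. Soc. 63 (1991).

\bibitem[DJ]{DJ} R. Dipper and G. James, \emph{The $q$-Schur algebra}, Proc. London Math. Soc. 59 (1989).

\bibitem[D]{D} S. Donkin, \emph{The $q$-Schur algebra}, London Math. Soc. Lecture Note Ser. 253, Cambridge Univ. Press, 1998.

\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

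\bibitem[Ga]{Ga} D. Gaitsgory, \emph{Twisted Whittaker model and factorizable sheaves}, Selecta Math. 13 (2008).

\bibitem[G]{G} M. Grinberg, \emph{Morse groups in symmetric spaces corresponding to the symmetric group}, Selecta Math. 5 (1999).

\bibitem[Gr]{Gr} I. Grojnowski, \emph{Character sheaves on symmetric spaces}, Ph.D. thesis, MIT, 1992.

\bibitem[J]{J} H. Jacquet, \emph{Repr\'esentations distingu\'ees pour le groupe orthogonal}, C. R. Acad. Sci. Paris 312 (1991).

\bibitem[Ju]{Ju} D. Juteau, \emph{Modular Springer correspondence and decomposition matrices}, Ph.D. thesis, Universit\'e Paris 7, 2007.

\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[L]{L} G. Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. 75 (1984).

\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford Univ. Press, 1995.

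\bibitem[Ma]{Ma} C. Mautner, \emph{A geometric Schur functor}, Selecta Math. 20 (2014).

\bibitem[MV]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[N]{N} D. Nadler, \emph{Perverse sheaves on real loop Grassmannians}, Invent. Math. 159 (2005).

\end{thebibliography}

\end{document}
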